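\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bM{{\mathbf M}}
\def\bg{{\mathbf g}}
\def\bm{{\mathbf m}}
\def\bR{{\mathbf R}}
\def\bD{{\mathbf D}}
\def\bV{{\mathbf V}}
\def\bJ{{\mathbf J}}
\def\Ric{{\mathbf{Ric}}}
\def\X{{\mathcal X}}
\def\U{{\mathcal U}}
\def\E{{\mathcal E}}
\def\B{{\mathcal B}}
\def\F{{\mathcal F}}
\def\J{{\mathcal J}}
\def\C{{\mathcal C}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\sg{{\mathsf g}}
\def\sq{{\mathsf q}}
\def\p{\partial}
\def\tp{\tilde\partial}
\def\les{\lesssim}
\def\La{\Lambda}
\def\ga{\gamma}
\def\supp{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Shell crossing and the Einstein--Vlasov system]
{Absence of shell-crossing singularities for the Einstein--Vlasov system without symmetry}
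\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

Let $(\bM,\bg)$ be a time oriented $(3+1)$-dimensional space-time, and let $P\subset T\bM$ be the bundle of future directed unit timelike vectors. A gas of collisionless particles of unit mass is described by a function $f\ge0$ on $P$. It is coupled to gravity through the Einstein--Vlasov system
\begin{equation}\label{EV}
\Ric-\frac12(\operatorname{tr}\Ric)\,\bg=\int_{P_x}p\otimes p\,f\,d\mu_{P_x},\qquad \X f=0,
\end{equation}
where $\X$ generates the geodesic flow. All solutions in this paper are smooth, and we make the usual assumption that
\begin{equation*}
\supp f\cap P|_K\ \mbox{ is compact for every compact set } K\subset\bM. \tag{{\bf A0}}
\end{equation*}
Smooth initial data with this property have a maximal globally hyperbolic development, which satisfies ({\bf A0}); see \cite{CB,CBG,Rin}.

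A solution of the Einstein equations can break down because of its matter model while gravity stays weak. The standard example is shell crossing for dust \cite{YSM}. There the density and the curvature blow up, but the metric remains $C^1$ in suitable coordinates, a property which Szekeres and Lun \cite{SL} include in their definition of a shell crossing. A main reason for using (\ref{EV}) in the study of cosmic censorship is the expectation that collisionless matter produces no singularities of this kind; see \cite{Ren,An}. In Newtonian gravity this follows from the global existence theorems of \cite{Pf,LP}. In general relativity it has been proved under symmetry assumptions, for example in spherical symmetry away from the center \cite{RRS,DR} and in $T^2$ symmetry \cite{ARW}. Without symmetry the question has, to our knowledge, remained open.

Two kinds of earlier results come close. The local theory for (\ref{EV}) \cite{CB,Rin} continues a solution, in a fixed gauge, as long as higher derivatives of $\bg$ and derivatives of $f$ stay bounded. This does not exclude shell crossing. In vacuum, Klainerman and Rodnianski \cite{KR} proved that a constant mean curvature foliation continues as long as its second fundamental form $k$ and the gradient of the logarithm of its lapse $n$ are bounded. Wang \cite{W} showed that it is enough to have
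$$
\int\big(\|k\|_{L^\infty}+\|\nabla\log n\|_{L^\infty}\big)\,dt<\infty .
$$
Parlongue \cite{Par} gave a localized criterion. Shao \cite{Shao} treated scalar and Maxwell fields, with an additional pointwise bound on the matter field. None of these works covers Vlasov matter.

We call an open set $\U\subset\bM$ with coordinates $(t,x)\in(-\delta,0)\times B_\delta$ a {\it Lipschitz chart} if, for some constant $A_0$,
\begin{equation*}
|\bg_{\mu\nu}|+|\bg^{\mu\nu}|+|\p_\lambda\bg_{\mu\nu}|\le A_0,\qquad \bg^{00}\le-A_0^{-1}\quad\mbox{on }\U. \tag{{\bf A1}}
\end{equation*}
The origin is thus a possible first singularity at which the connection stays bounded. No gauge condition is imposed, and nothing is assumed about $f$ as $t\to0$. We set $\U_h=(-h,0)\times B_h$. Our first main result says that the origin is in fact a regular point.

\begin{theorem}[Main theorem I]\label{main1}
Let $(\bM,\bg,f)$ be a solution of (\ref{EV}) satisfying $({\bf A0})$, and let $\U$ be a Lipschitz chart. Then there is $h>0$ with the following properties.
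\begin{enumerate}
\item[(i)] The curvature tensor $\bR$, the function $f$, and each of their covariant derivatives are bounded on $\U_h$.
\item[(ii)] If $\bM$ is a maximal globally hyperbolic development, then $\U_h$ has compact closure in $\bM$.
\end{enumerate}
\end{theorem}

This gives an inextendibility statement in the Lipschitz class studied by Sbierski \cite{Sb}, and a continuation criterion.

\begin{corollary}\label{cor}
Let $(\bM,\bg,f)$ be a maximal globally hyperbolic development satisfying $({\bf A0})$.
\begin{enumerate}
\item[(a)] Let $\bM$ be isometrically embedded as an open subset of a manifold $\tilde\bM$ with a locally Lipschitz Lorentz metric, and let $q\in\tilde\bM$. Suppose that near $q$ there is a smooth function $\phi$ with timelike gradient such that $\phi(q)=0$ and $\{\phi<0\}\subset\bM$. Then $q\in\bM$.
\item[(b)] Let $[t_0,t_*)\times\Sigma\subset\bM$ be a slab with $\Sigma$ closed and $t_*<\infty$. If the bounds in $({\bf A1})$ hold in the charts given by a finite atlas of $\Sigma$, then the slab has compact closure in $\bM$.
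\end{enumerate}
\end{corollary}

Theorem \ref{main1} does not exclude singularities at which the connection blows up. The proof uses that the particles are massive and have bounded momenta initially. Moreover, ({\bf A1}) involves all first derivatives of the metric, so for $f=0$ the theorem does not contain those of \cite{KR,W}. We do not know whether bounds on $k$ and $\nabla\log n$ alone suffice for (\ref{EV}).

We now describe the difficulty. Condition ({\bf A1}) controls the momenta of the particles, and hence $\Ric$. But the source in the Bianchi equations is $\bD\Ric$, so we need derivatives of $f$. These are governed by the Jacobi equation along the trajectories, whose coefficient is the full curvature tensor. A direct estimate bounds the first derivatives of $f$ by $\exp(C\|\bR\|_{L^\infty}^{1/2})$, which is far too large to be put back into the Bianchi equations.

We overcome this with the central idea of \cite{W}. In that paper the $L^\infty$ information on $k$ is too weak to control the evolution of the metric. Wang observes that $k$ is needed only along one timelike curve at a time. She represents $k$, by means of its wave equation, at a vertex which moves along this curve, and obtains a bound on $\sup_x\int|k|^2dt$. We apply this idea to $\bR$ and $\bD\bR$ along the trajectories of the particles. The Kirchhoff formula used in \cite{W} requires regular light cones, which ({\bf A1}) does not provide. We use instead that the wave operator is elliptic on functions which are constant in a timelike direction. Centering the Green function of this elliptic operator at the moving particle gives
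\begin{equation}\label{idea}
\bR(\ga(t))=\frac{d}{dt}G+H,
\end{equation}
where $G$ and $H$ are bounded up to a logarithm of the curvature. This leads to our second main result, which does not use the field equations. We denote the Minkowski metric by $\bm$, and for a Jacobi field $J$ along a geodesic with velocity $p$ we write $\bJ=(J,\bD_pJ)$.

\begin{theorem}[Main theorem II]\label{main2}
Let $\ga(t)=(t,X(t))$, $t\in I$, be a geodesic of a smooth Lorentz metric $\bg$, where $I$ is a compact interval of length at most $1$. Assume that on the tube $\{t\in I,\ |x-X(t)|\le1\}$ we have $|\Ric|\le A$ and
\begin{equation}\label{norm}
|\bg_{\mu\nu}-\bm_{\mu\nu}|\le10^{-2},\qquad|\p_\lambda\bg_{\mu\nu}|\le1 .
\end{equation}
Assume that the affinely parametrized velocity $p$ of $\ga$ satisfies
\begin{equation}\label{mom}
|p|\le A,\qquad\bg(p,p)\le-A^{-1}.
\end{equation}
Let $N\ge1$ be an integer such that, for all $t\in I$ and with $B=B_{2^{-N}}(X(t))$,
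$$
\|\bR(t)\|_{L^6(B)}+\|\bD\Ric(t)\|_{L^6(B)}\le2^{N/2}.
$$
Then every Jacobi field along $\ga$ satisfies
$$
|\bJ(t')|\le C_*N\,e^{C_*N|t-t'|}\,|\bJ(t)|,\qquad t,t'\in I,
$$
where $C_*$ depends only on $A$.
\end{theorem}

On a short time interval the first derivatives of $f$ are therefore bounded by a small power of
$$
\La\sim\|\bD\bR\|_{L^\infty_tL^2_x}+\|\nabla^2f\|_{L^\infty_tL^2_{x,p}} ,
$$
where $\nabla$ denotes differentiation in phase space. A second application of (\ref{idea}), this time to $\bD\bR$, gains a fixed power of $\La$ in the estimate for $\nabla^2f$. The gain exceeds the loss, and we obtain $\La\le C\La^{9/10}$.

The gap between the speed of the particles and the speed of light has long been used for the Vlasov--Maxwell system on Minkowski space. It underlies the logarithmic estimate of Glassey and Strauss \cite{GS} and the smoothing effect of Bouchut, Golse and Pallard \cite{BGP}. Integration of the field along trajectories appears in the work of Pallard \cite{Pal} and of Jabin and Masmoudi \cite{JM}. In our setting the wave which is being estimated is the curvature of the background itself, and the background is only Lipschitz, in an arbitrary gauge.

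The plan of the paper is as follows. Section \ref{pre} contains the consequences of ({\bf A1}) for the matter and for the Bianchi equations. In Section \ref{rep} we derive the representation formula along timelike geodesics, and in Section \ref{jac} we use it to prove Theorem \ref{main2}. In Section \ref{dist} we estimate the derivatives of $f$, and in Section \ref{cones} we close the estimates at all orders. Theorem \ref{main1} and Corollary \ref{cor} are proved in Section \ref{final}. The appendix contains a lemma on maximal developments.

\section{\bf Preliminaries}\label{pre}

Consider a Lipschitz chart. The metric extends continuously to $t=0$, and a linear change of coordinates preserving $\{t<0\}$ makes it equal to $\bm$ at the origin. The system (\ref{EV}) is invariant under time reversal and under the scaling $(\bg,f)\mapsto(\lambda^2\bg,\lambda^{-2}f)$. We dilate the metric and the coordinates by the same large factor. We may then assume that $t$ increases to the future, that the solution is smooth on $[-1,0)\times\overline B_{10}$, and that (\ref{norm}) holds there. In particular $|dx/dt|\le1.1$ on causal curves.

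Let $e_0$ be the future unit normal to the slices of $t$, and let $e_1,e_2,e_3$ be obtained from $\p_1,\p_2,\p_3$ by the Gram--Schmidt process. The coordinate components of $e_a$ are smooth functions of $\bg_{\mu\nu}$, so the connection 1-forms $\omega_{ab}$ of this frame are bounded. The norm $|F|$ of a tensor is the Euclidean norm of its frame components. It is comparable to the norm of the coordinate components.

The symbol $\p_i$ always denotes a spatial derivative. The symbols $c^i$ denote matrices whose entries are smooth functions of $\bg_{\mu\nu}$. They may change from line to line, and they are uniformly Lipschitz. Until the end of Section \ref{jac}, the constants in $\les$ and $O(\cdot)$ depend only on the number of derivatives and on the number $A$ of Theorem \ref{main2} or Lemma \ref{matter}.

\subsection{\bf The distribution function}

It is convenient to extend $f$ off the mass shell. Fix $\chi\in C_c^\infty(1/2,2)$ with $\chi\ge0$, $\chi(1)>0$ and $\int m^5\chi\,dm=1$. We replace $f$ by the function $\chi(m)f(x,p/m)$ on the future cones, where $m^2=-\bg(p,p)$. This function is still constant along geodesics, and the right side of the first equation in (\ref{EV}) equals $\int p\otimes p\,f\,d^4p$.

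For a tensor $F$ which depends on $(t,x,p)$, let $\bD_aF$ be the horizontal covariant derivative and let $\bV_aF=\p F/\p p^a$. We set
$$
\nabla F=(\bD F,\bV F),\qquad\X F=p^a\bD_aF .
$$

\begin{lemma}\label{matter}
There is $A$ such that, over $[-1,0)\times B_8$, we have $f\le A$ and $|\Ric|\le A$, and (\ref{mom}) holds on $\supp f$. Moreover,
\begin{equation}\label{ricf}
|\bD^j\Ric|(t,x)\les\|\nabla^jf(t,x,\cdot)\|_{L^2_p},\qquad j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Followed to the past, a particle over this region reaches the compact set $\{-1\}\times\overline B_{10}$, where ({\bf A0}) applies. Along its trajectory $f$ and $m$ are constant. Since the Christoffel symbols are bounded, so is the $t$-derivative of the logarithm of $p(t)=p^\mu\p_\mu t$, and $p(t)$ is comparable to $|p|$. This bounds $f$ and $p$, and then $\Ric$. The inequality (\ref{ricf}) follows by differentiating (\ref{EV}) under the integral.
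\end{proof}

\subsection{\bf The Bianchi equations}

Here we use only (\ref{norm}) and $|\Ric|\le A$. Let
$$
\Omega_{ab}=d\omega_{ab}+\omega_{ac}\wedge\omega^c{}_b=\tfrac12\bR_{ab\mu\nu}\,dx^\mu\wedge dx^\nu
$$
be the curvature forms. More generally, let $U_m$ be the family of 2-forms obtained from $\bD^m\bR$ by taking frame components in all but the last two indices, so that $U_0=\Omega$. We write $*$ for the Hodge operator on forms, and we set $(\star U)_{ab}=\frac12\epsilon_{ab}{}^{cd}U_{cd}$ for a family $U_{ab}$. Finally, let
$$
S_m=|\bD^m\bR|+|\bD^{m+1}\Ric|+\sum_{i+j=m-1}|\bD^i\bR||\bD^j\bR| .
$$
Thus $S_0=|\bR|+|\bD\Ric|$ and $S_1=|\bD\bR|+|\bD^2\Ric|+|\bR|^2$.

\begin{lemma}\label{bianchi}
There is a family $Z$ of smooth 2-forms with $|Z|\les1$ such that
\begin{equation}\label{dual}
*\,d\omega+Z=d(\star\omega).
\end{equation}
Moreover,
\begin{align}
&d\omega=c^i\p_i\omega+O(1),\qquad\bR=c^i\p_i\omega+O(1),\label{spat}\\
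&|dU_m|+|d*U_m|\les S_m,\label{maxw}\\
&\bD\bR=c^i\p_i\bR+O(S_0).\label{spat1}
\end{align}
\end{lemma}

\begin{proof}
The left and right duals of the Weyl tensor agree, and $\bR$ differs from the Weyl tensor by an expression which is linear in $\Ric$. Hence $*\Omega=\star\Omega+O(1)$. Since $\Omega=d\omega+O(1)$ and $\star$ has constant coefficients, (\ref{dual}) follows.

A 2-form $U$ is determined by the restrictions of $U$ and $*U$ to a slice, which are its magnetic and electric parts. The linear map which recovers $U$ depends smoothly on $\bg_{\mu\nu}$. The restrictions of $d\omega$ and $d(\star\omega)$ contain only spatial derivatives of $\omega$. With (\ref{dual}) this gives (\ref{spat}).

The Bianchi identities are $\bD_{[\lambda}\bR_{|ab|\mu\nu]}=0$ and $\bD^\mu\bR_{ab\mu\nu}=\bD_a\Ric_{b\nu}-\bD_b\Ric_{a\nu}$. Commuting them with $\bD^m$ produces the quadratic terms in $S_m$. Passing to frame components produces terms of size $|\omega||\bD^m\bR|$. This proves (\ref{maxw}).

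By (\ref{maxw}) with $m=0$, the time derivatives of the restrictions of $\Omega$ and $*\Omega$ to the slices have the form $c^i\p_i\bR+O(S_0)$. Hence so does $\p_t\bR$, and (\ref{spat1}) follows.
\end{proof}

\subsection{\bf Energy and Sobolev-type inequalities}

Let $0<\tau\le1/4$ and $-\tau<t_1<0$. For $1/2\le\rho\le3$ we set
$$
\Sigma_{t,\rho}=\{t\}\times\overline B_{\rho-2t},\qquad\C_\rho=\bigcup_{-\tau\le t\le t_1}\Sigma_{t,\rho}.
$$
The lateral boundary of the cone $\C_\rho$ is spacelike. A past directed causal curve which starts in $\C_\rho$ stays there until it reaches $t=-\tau$.

\begin{lemma}\label{energy}
For $-\tau\le t\le t_1$ and $m\ge0$,
$$
\|\bD^m\bR\|_{L^2(\Sigma_{t,\rho})}\les\|\bD^m\bR\|_{L^2(\Sigma_{-\tau,\rho})}+\int_{-\tau}^t\|S_m\|_{L^2(\Sigma_{t',\rho})}\,dt' .
$$
\end{lemma}

\begin{proof}
Add up the Maxwell energy-momentum tensors of the 2-forms in $U_m$, and contract the sum with $e_0$. The energy density is comparable to $|\bD^m\bR|^2$. Since $\bD e_0$ is bounded, (\ref{maxw}) shows that the divergence of this current is $O(|\bD^m\bR|S_m)$. The flux through the lateral boundary has the favorable sign, by the dominant energy condition. Integrating over the cone gives the claim.
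\end{proof}

\begin{lemma}\label{sob}
On $\Sigma_{t,\rho}$ every tensor $F$ satisfies
\begin{equation}\label{sob1}
\|F\|_{L^6}\les\|\bD F\|_{L^2}+\|F\|_{L^2},\qquad
\|F\|_{L^\infty}^2\les\|F\|_{L^6}\big(\|\bD F\|_{L^6}+\|F\|_{L^6}\big).
\end{equation}
The curvature tensor satisfies
\begin{equation}\label{L4}
\|\bR\|_{L^4}^2\les\|\bD\bR\|_{L^2}+\|\bR\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|\p_iF|\les|\bD F|+|F|$, the inequalities (\ref{sob1}) follow from their Euclidean versions on a ball $B$. For (\ref{L4}) we insert (\ref{spat}) into one factor of $|\bR|^4$ and integrate by parts. As $\omega$ is bounded,
$$
\int_B|\bR|^4\les\int_B|\bR|^2\big(|\bD\bR|+|\bR|\big)+\int_{\p B}|\bR|^3 .
$$
By the trace inequality for $W^{1,1}(B)$, the boundary integral is bounded by a multiple of the first integral on the right. The Cauchy--Schwarz inequality now gives (\ref{L4}).
\end{proof}

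A similar integration by parts is used for the Ricci flow in \cite{KMW}.

\section{\bf A representation formula along timelike geodesics}\label{rep}

Let $\ga$ be a geodesic satisfying (\ref{mom}), and assume (\ref{norm}) on the tube of radius $1$ around it. We put
$$
v(t)=\frac{dX}{dt},\qquad\sg(t)=\bg(\ga(t)).
$$
The pair $(\sg,v)$ stays in a compact set on which $(1,v)$ is timelike for $\sg$, and its $t$-derivative is bounded. We introduce the spatial operators
$$
\tp_0=-v^i\p_i,\qquad\tp_i=\p_i,\qquad\Delta_\sq=\sg^{\alpha\beta}\tp_\alpha\tp_\beta=\sq^{ij}\p_i\p_j .
$$
For $\xi\ne0$ the covector $(-v\cdot\xi,\xi)$ annihilates the timelike vector $(1,v)$, so it is spacelike. The matrix $\sq=(\sq^{ij})$ is therefore uniformly positive definite. This is where the mass of the particles is used.

Fix a radial function $\varphi\in C_c^\infty(\mathbb R^3)$ with $\int\varphi=1$, and define
$$
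\varphi_r(y)=r^{-3}(\det\sq)^{-1/2}\varphi(\sq^{-1/2}y/r).
$$
We take the support of $\varphi$ so small that $\varphi_r$ is supported in $|y|<r$. The function $8\varphi(2y)-\varphi(y)$ is radial and has mean zero. By Newton's theorem it is the Laplacian of a smooth function $\Theta$, supported in any centered ball which contains $\supp\varphi$. Hence
\begin{equation}\label{theta}
\varphi_{r/2}-\varphi_r=\Delta_\sq\Theta_r,\qquad\Theta_r(y)=r^{-1}(\det\sq)^{-1/2}\Theta(\sq^{-1/2}y/r).
\end{equation}
For a 2-form $U$ we average the coordinate components and write
$$
\av U_r(t)=\int\varphi_r(x-X(t))\,U(t,x)\,dx .
$$
In this section and the next, $B_r$ means $B_r(X(t))$.

\begin{lemma}\label{onescale}
Let $U$ and $Z$ be smooth 2-forms, let $S=(dU,\,d(*U+Z))$, and let $0<r\le1$. Then
$$
\av U_{r/2}-\av U_r=\frac{d}{dt}G_r+H_r,
$$
where
\begin{align*}
G_r&=\int K_1U\,dx+O\Big(r^{-2}\int_{B_r}|Z|\,dx\Big),\\
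H_r&=\int K_2U\,dx+O\Big(\int_{B_r}\big(r^{-3}|Z|+r^{-2}|S|\big)\,dx\Big).
\end{align*}
The matrix valued kernels $K_1,K_2$ are supported in $B_r$, and they satisfy $|K_l|+r|\p_iK_l|\les r^{-2}$.
\end{lemma}

\begin{proof}
For a constant metric $\sg$ and a covector $\zeta$, let
$$
\B(\sg,\zeta)U=(\zeta\wedge U,\ \zeta\wedge*_\sg U).
$$
We have $\sg^{-1}(\zeta,\zeta)U=\iota_\zeta(\zeta\wedge U)+\zeta\wedge\iota_\zeta U$ and $\iota_\zeta U=\pm*_\sg(\zeta\wedge*_\sg U)$. Hence there is a linear map $\B'(\sg,\zeta)$, linear in $\zeta$ and smooth in $\sg$, such that
\begin{equation}\label{symb}
\B'(\sg,\zeta)\B(\sg,\zeta)=\sg^{-1}(\zeta,\zeta)\,\mathrm{Id}.
\end{equation}
We define
$$
\Xi(t,x)=\B'(\sg(t),dx^\beta)\,(\tp_\beta\Theta_r)(x-X(t)).
$$
By (\ref{theta}) and (\ref{symb}),
\begin{equation}\label{xi1}
(\tp_\alpha\Xi)\,\B(\sg,dx^\alpha)=(\varphi_{r/2}-\varphi_r)(x-X(t))\,\mathrm{Id}.
\end{equation}
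By the chain rule $\p_t\Xi=\tp_0\Xi+\Xi'$, where $\Xi'$ comes from differentiating the parameters $(\sg,v)$. Both $\Xi$ and $\Xi'$ are supported in $B_r$, and their spatial derivatives of order $l$ are $O(r^{-2-l})$.

Let $\F=(U,*U+Z)$. In components, the equation $d\F=S$ reads $\p_\alpha(dx^\alpha\wedge\F)=S$, and
$$
dx^\alpha\wedge\F=\B(\bg,dx^\alpha)U+(0,dx^\alpha\wedge Z).
$$
We set $G_r=\int\Xi\,(dt\wedge\F)\,dx$. Integrating by parts in $x$ gives
$$
\frac{d}{dt}G_r=\int(\tp_\alpha\Xi)(dx^\alpha\wedge\F)\,dx+\int\Xi'\,(dt\wedge\F)\,dx+\int\Xi\,S\,dx .
$$
In the first integral we write $\B(\bg,\cdot)=\B(\sg,\cdot)+(\B(\bg,\cdot)-\B(\sg,\cdot))$ and use (\ref{xi1}). This gives the formula, with
$$
K_1=\Xi\,\B(\bg,dt),\qquad
K_2=-\Xi'\,\B(\bg,dt)-(\tp_\alpha\Xi)\big(\B(\bg,dx^\alpha)-\B(\sg,dx^\alpha)\big).
$$
The bounds on these kernels hold because $|\bg-\sg|\les r$ and $|\p\bg|\les1$ on $B_r$.
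\end{proof}

We now sum over all scales below $r$. For a function $w\ge0$ let
$$
I_rw(t,x)=\int_{|y|\le r}|y|^{-2}\,w(t,x+y)\,dy .
$$
The inequalities of Young and H\"older give
\begin{equation}\label{Ir}
\|I_rw\|_{L^2(\Sigma_{t,\rho})}\les r\|w\|_{L^2(\Sigma_{t,\rho+r})},\qquad
I_rw(t,x)\les r^{1/2}\|w(t)\|_{L^6(B_r(x))}.
\end{equation}

\begin{proposition}\label{fine}
For a smooth 2-form $U$ and $0<r\le1$ we have
$$
U(\ga(t))=\av U_r+\frac{d}{dt}G+H,\qquad
|G|+|H|\les I_r\big(|U|+|dU|+|d*U|\big)(\ga(t)).
$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{onescale} with $Z=0$ at the scales $r_j=2^{-j}r$, $j\ge0$. Then
$$
|G_{r_j}|+|H_{r_j}|\les r_j^{-2}\int_{B_{r_j}}\big(|U|+|dU|+|d*U|\big)\,dx .
$$
The sum of $r_j^{-2}$ over those $j$ with $r_j\ge|y|$ is $O(|y|^{-2})$. Since $U$ is smooth, the series $G=\sum G_{r_j}$ and $H=\sum H_{r_j}$ converge uniformly in $t$, and $\av U_{r_j}\to U(\ga(t))$ uniformly. Hence $G$ is $C^1$ and the formula holds.
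\end{proof}

\section{\bf Jacobi fields: proof of main theorem II}\label{jac}

We first prove the precise form of (\ref{idea}).

\begin{proposition}\label{logdec}
Under the assumptions of Theorem \ref{main2},
$$
\Omega(\ga(t))=\frac{d}{dt}G+H,\qquad|G|+|H|\les N .
$$
\end{proposition}

\begin{proof}
Let $r_0=2^{-N}$. Since $\Omega=d\omega+O(1)$, we have
$$
\Omega(\ga(t))=\big(\Omega(\ga(t))-\av\Omega_{r_0}\big)
+\sum_{j=0}^{N-1}\big(\av{d\omega}_{2^{-j-1}}-\av{d\omega}_{2^{-j}}\big)+\av{d\omega}_1+O(1).
$$
To the first term we apply Proposition \ref{fine}. By (\ref{maxw}) and (\ref{Ir}), its contribution to $|G|+|H|$ is at most a multiple of
$$
r_0^{1/2}\|S_0\|_{L^6(B_{r_0})}\le1 .
$$

At the larger scales we cannot use (\ref{maxw}), because it contains the product of the curvature with the merely bounded function $\omega$. We use (\ref{dual}) instead. It shows that Lemma \ref{onescale} applies to $U=d\omega$ with $|Z|\les1$ and $S=0$. By (\ref{spat}) and an integration by parts, every Lipschitz kernel $K$ supported in $B_1$ satisfies
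$$
\Big|\int K\,d\omega\,dx\Big|\les\int\Big(|K|+\sum_i|\p_iK|\Big)\,dx .
$$
It follows that $|\av{d\omega}_1|\les1$, and that $|G_r|+|H_r|\les1$ at each of the $N$ scales $r=2^{-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let a dot denote the derivative with respect to the affine parameter $s$. In a parallel frame along $\ga$ the Jacobi equation reads
\begin{equation}\label{jacobi}
\ddot J=\cR J,\qquad\cR^c{}_b=\bR^c{}_{dab}\,p^dp^a .
\end{equation}
We choose the parallel frame to agree with $(e_a)$ at one point. Since $\omega$ is bounded, the transition matrix and its inverse are bounded and uniformly Lipschitz in $t$. The same is true of $p$ and of $(dt/ds)^{\pm1}$. Thus $\cR$ is obtained from $\Omega(\ga(t))$ by a linear map which is bounded and uniformly Lipschitz in $t$. Proposition \ref{logdec} and the product rule then give, with new matrices $G$ and $H$,
$$
\cR=\dot G+H,\qquad|G|+|H|\les N .
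$$
Put $W=\dot J-GJ$. Then
$$
\dot J=GJ+W,\qquad\dot W=(H-G^2)J-GW .
$$
The quantity $Y=N|J|+|W|$ therefore satisfies $|\dot Y|\les NY$. Since $|\bJ|\les Y\les N|\bJ|$, Gronwall's inequality completes the proof.
\end{proof}

\section{\bf Estimates for the distribution function}\label{dist}

We return to the solution of Section \ref{pre}. Let $A$ be as in Lemma \ref{matter}, let $C_*$ be the corresponding constant in Theorem \ref{main2}, and fix
\begin{equation}\label{tau}
\tau=\min\Big\{\frac14,\ \frac{\log2}{40\,C_*}\Big\}.
\end{equation}
From now on, constants may also depend on the solution at the compact slice $\{-\tau\}\times\overline B_8$. {\it They never depend on $t_1$.} We write
$$
\|F\|_{q,\rho}=\sup_{-\tau\le t\le t_1}\|F\|_{L^q(\Sigma_{t,\rho})},
$$
where the norm includes the variable $p$ if $F$ depends on it.

By a {\it trajectory} we mean a geodesic in the support of $f$, followed to the past from a point over $\C_\rho$ down to $t=-\tau$. It stays in $\C_\rho$, and the results of Sections \ref{rep} and \ref{jac} apply to it. We denote its position in phase space at time $t$ by $z(t)$. All derivatives of $f$ vanish outside $\supp f$.

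The geodesic flow preserves the Liouville measures on the slices. On $\supp f$ these are comparable to $dx\,dp$, and the momenta are bounded. Hence for $t'\le t$ and any function $w$ of $(t,x)$ or of $(t,x,p)$,
\begin{equation}\label{liou}
\|w(z(t'))\|_{L^2(\{z(t)\in\supp f\}\mbox{ \scriptsize over }\Sigma_{t,\rho})}\les\|w\|_{L^2(\Sigma_{t',\rho})}.
\end{equation}

Let $\J(\rho)\ge1$ be the smallest number such that $|\bJ(t')|\le\J(\rho)|\bJ(t)|$ for all $t'\le t$ and all Jacobi fields along trajectories in $\C_\rho$. We let $\nabla F$ act on a Jacobi field by $\nabla F(\bJ)=J^b\bD_bF+\dot J^b\bV_bF$. The notation $F_1\cdot F_2$ stands for a contraction whose coefficients are polynomials in $p$.

\begin{lemma}\label{comm}
Along a trajectory, any Jacobi fields $\bJ_1,\dots,\bJ_k$ satisfy
\begin{equation}\label{Qk}
\frac{d}{ds}\nabla^kf(\bJ_1,\dots,\bJ_k)=Q_k(\bJ_1,\dots,\bJ_k),
\end{equation}
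where $Q_1=0$ and
\begin{equation}\label{Qk1}
|Q_k|\les\sum_{l=1}^{k-1}\sum_{j=0}^{k-l}|\bD^j\bR|\,|\nabla^lf| .
\end{equation}
For $k=2$ we have more precisely
\begin{equation}\label{Q2}
Q_2(\bJ_1,\bJ_2)=-(\bD_{J_1}\bR)^c{}_{dab}\,p^dp^aJ_2^b\,\bV_cf+O\big(|\bR||\nabla f||\bJ_1||\bJ_2|\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\bD p=0$, $[\bD,\bV]=0$ and
$$
[\bD_a,\bD_b]F=-\bR^c{}_{dab}\,p^d\,\bV_cF+\bR\cdot F,
$$
where the last term is absent for scalars. Therefore
\begin{equation}\label{XV}
\X\bV_bF=\bV_b\X F-\bD_bF,\qquad
\X\bD_bF=\bD_b\X F-\cR^c{}_b\bV_cF+\bR\cdot F .
\end{equation}
Write (\ref{jacobi}) as $\dot\bJ=\mathbb A\bJ$, with $\mathbb A(J,K)=(K,\cR J)$. Then (\ref{XV}) says that
$$
\X\nabla F=\nabla\X F-\nabla F\circ\mathbb A+\bR\cdot F .
$$
Since $\X f=0$, induction on $k$ gives
$$
\X\nabla^kf=-\sum_{i=1}^k\nabla^kf(\dots,\mathbb A\,\cdot\,,\dots)+Q_k,
$$
with $\mathbb A$ in the $i$-th slot, where $Q_1=0$ and
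$$
Q_{k+1}=\nabla Q_k-\sum_{i=1}^k\nabla^kf(\dots,(\nabla\mathbb A)\,\cdot\,,\dots)+\bR\cdot\nabla^kf .
$$
This proves (\ref{Qk}). The only nonzero blocks of $\nabla\mathbb A$ are $\bD\cR$ and $\bV\cR$, which are linear in $\bD\bR$ and in $\bR$ respectively. The formulas (\ref{Qk1}) and (\ref{Q2}) follow.
\end{proof}

We integrate (\ref{Qk}) using Jacobi fields with unit data at the final time $t$. This gives
\begin{equation}\label{duh}
|\nabla^kf|(z(t))\les\J(\rho)^k\Big(1+\int_{-\tau}^t|Q_k|(z(t'))\,dt'\Big),
\end{equation}
and in particular
\begin{equation}\label{df}
\|\nabla f\|_{\infty,\rho}\les\J(\rho).
\end{equation}
For $k=2$ the estimate (\ref{duh}) is not good enough, because it contains $\bD\bR$ with no gain. The next result improves it.

\begin{proposition}\label{second}
For $0<r\le1$ let
$$
w_r(t,x)=I_rS_1(t,x)+r^{-4}\int_{B_r(x)}S_0(t,y)\,dy+|\bR|(t,x).
$$
Then every trajectory $\ga$ in $\C_\rho$ satisfies
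$$
|\nabla^2f|(z(t))\les\J(\rho)^3\Big(1+w_r(\ga(t))+w_r(\ga(-\tau))+\int_{-\tau}^tw_r(\ga(t'))\,dt'\Big).
$$
Consequently, for $q=2$ and for $q=\infty$,
\begin{equation}\label{d2f}
\|\nabla^2f\|_{q,\rho}\les\J(\rho)^3\big(1+\|w_r\|_{q,\rho}\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\J=\J(\rho)$. Take Jacobi fields with $|\bJ_1(t)|=|\bJ_2(t)|=1$, and integrate (\ref{Qk}) from $-\tau$ to $t$. The initial value is $O(\J^2)$. By (\ref{df}), the error term in (\ref{Q2}) contributes $O(\J^3\int|\bR|\,dt')$.

The main term of (\ref{Q2}) contributes
$$
\int_{-\tau}^ta(t')\,U_1(\ga(t'))\,dt' .
$$
Here $a$ is obtained from $J_1\otimes J_2\otimes\bV f$ by a linear map which is bounded and uniformly Lipschitz in $t'$. The covariant derivatives of the three factors along $\ga$ are $\dot J_1$, $\dot J_2$ and $\X\bV f=-\bD f$. None of them contains the curvature. Hence
$$
|a|+|da/dt'|\les\J^3 .
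$$
Proposition \ref{fine} and (\ref{maxw}) give
$$
U_1(\ga(t'))=\av{U_1}_r+\frac{d}{dt'}G+H,\qquad|G|+|H|\les I_rS_1(\ga(t')).
$$
By (\ref{spat1}) and an integration by parts in $x$,
$$
|\av{U_1}_r|\les r^{-4}\int_{B_r(X(t'))}S_0\,dy .
$$
Integrating the term with $G$ by parts in $t'$, we obtain the pointwise estimate. It gives (\ref{d2f}) for $q=\infty$ at once, and for $q=2$ by (\ref{liou}) and Minkowski's inequality.
\end{proof}

\section{\bf Estimates on the cones}\label{cones}

We define
$$
\E_m(\rho)=2+\sum_{j\le m}\|\bD^j\bR\|_{2,\rho}+\sum_{l\le m+1}\|\nabla^lf\|_{2,\rho}.
$$
This is finite because $t_1<0$, and it is nondecreasing in $\rho$. Our aim is to bound it independently of $t_1$. Since the averages in Section \ref{rep} reach outside the cone, we need the following standard selection argument.

\begin{lemma}\label{pick}
Let $\E:[\rho_1,\rho_2]\to[2,\infty)$ be nondecreasing, and suppose that $\E(\rho_1)\ge64(\rho_2-\rho_1)^{-2}$. Then there is $\rho\ge\rho_1$ such that $\La=\E(\rho)$ and $r=\La^{-1/2}$ satisfy
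$$
\rho+2r\le\rho_2,\qquad\E(\rho+2r)\le2\La .
$$
\end{lemma}

\begin{proof}
Start at $\rho_1$, and replace $\rho$ by $\rho+2\E(\rho)^{-1/2}$ as long as this more than doubles $\E$. The steps add up to at most $7\E(\rho_1)^{-1/2}<\rho_2-\rho_1$. The process stops because $\E(\rho_2)$ is finite.
\end{proof}

\subsection{\bf The main estimate}

\begin{proposition}\label{E1}
We have $\E_1(2)\les1$ and $\J(3/2)\les1$.
\end{proposition}

\begin{proof}
We may assume that $\E_1(2)\ge64$. Lemma \ref{pick} on $[2,3]$ gives $\rho$, $\La=\E_1(\rho)\ge\E_1(2)$ and $r=\La^{-1/2}$ such that $\E_1(\rho+2r)\le2\La$. By (\ref{ricf}) and Lemma \ref{sob}, there is a constant $C_1\ge1$ with
\begin{equation}\label{S01}
\|\bR\|_{6,\rho+2r}+\|\bD\Ric\|_{6,\rho+2r}\le C_1\La,\qquad\|S_1\|_{2,\rho+2r}\les\La .
\end{equation}

Let $N$ be the least integer with $2^{N/2}\ge C_1\La$. Then $2^{-N}\le r$, so Theorem \ref{main2} applies to all trajectories in $\C_{\rho+r}$. By (\ref{tau}),
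$$
\J(\rho+r)\le C_*N\,2^{N/40}\les\La^{1/20}\log\La\les\La^{1/10}.
$$
By (\ref{df}) and (\ref{ricf}) we obtain
$$
\|\nabla f\|_{\infty,\rho+r}+\|\bD\Ric\|_{\infty,\rho+r}\les\La^{1/10}.
$$
Lemma \ref{energy} with $m=0$ and Gronwall's inequality then give
\begin{equation}\label{S0}
\|S_0\|_{2,\rho+r}\les\La^{1/10}.
\end{equation}
From (\ref{Ir}), (\ref{S01}) and (\ref{S0}) it follows that
$$
\|w_r\|_{2,\rho}\les r\La+r^{-1}\La^{1/10}\les\La^{3/5}.
$$
Hence (\ref{d2f}) yields
$$
\|\nabla^2f\|_{2,\rho}\les\La^{3/10}\La^{3/5}=\La^{9/10}.
$$
Together with (\ref{ricf}), (\ref{L4}) and (\ref{S0}), this shows that
$$
\|S_1\|_{L^2(\Sigma_{t,\rho})}\les\|\bD\bR\|_{L^2(\Sigma_{t,\rho})}+\La^{9/10}.
$$
Lemma \ref{energy} with $m=1$ and Gronwall's inequality give $\|\bD\bR\|_{2,\rho}\les\La^{9/10}$. We have now bounded every term of $\E_1(\rho)$. Thus $\La\les\La^{9/10}$, and so $\E_1(2)\le\La\les1$.

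By (\ref{ricf}) and (\ref{sob1}) it follows that $\|S_0\|_{6,2}\les1$. Theorem \ref{main2} now applies in $\C_{3/2}$ with $N\les1$, which gives $\J(3/2)\les1$.
\end{proof}

\subsection{\bf Higher derivatives}

\begin{lemma}\label{lin}
Let $m\ge2$ and $1/2\le\rho\le3/2$. If $\E_{m-1}(\rho)\les1$, then
$$
\E_m(\rho)\les1+\|\nabla^2f\|_{\infty,\rho}.
$$
\end{lemma}

\begin{proof}
All norms below are taken on $\Sigma_{t,\rho}$. Let
$$
y(t)=1+\|\bD^m\bR\|_{L^2}+\|\nabla^{m+1}f\|_{L^2}.
$$
By (\ref{sob1}) and the hypothesis, $\|\bD^j\bR\|_{L^\infty}\les y(t)$ for $j\le m-2$.

In each quadratic term of $S_m$, one factor has at most $m-2$ derivatives and the other has at most $m-1$. With (\ref{ricf}) this gives $\|S_m\|_{L^2}\les y(t)$.

The terms of $Q_{m+1}$ are bounded by $|\bD^j\bR||\nabla^lf|$, with $1\le l\le m$ and $j+l\le m+1$. There are three cases.
\begin{itemize}
\item If $l=1$, the $L^2$ norm is $O(y(t))$, by (\ref{df}) and Proposition \ref{E1}.
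\item If $j\le m-2$, it is at most $\|\bD^j\bR\|_{L^\infty}\|\nabla^lf\|_{L^2}\les y(t)$.
\item Otherwise $(j,l)=(m-1,2)$, and it is $O(\|\nabla^2f\|_{\infty,\rho})$.
\end{itemize}
Lemma \ref{energy}, (\ref{duh}) and (\ref{liou}) therefore give
$$
y(t)\les1+\|\nabla^2f\|_{\infty,\rho}+\int_{-\tau}^ty(t')\,dt',
$$
and we conclude by Gronwall's inequality.
\end{proof}

\begin{proposition}\label{all}
For every $m$ we have $\|\bD^m\bR\|_{\infty,1/2}+\|\nabla^mf\|_{\infty,1/2}\les1$.
\end{proposition}

\begin{proof}
Let $\rho+r\le3/2$ and $\rho\ge1/2$. By Proposition \ref{E1} and (\ref{sob1}),
$$
\|S_0\|_{6,\rho+r}\les1,\qquad\|\bR\|_{\infty,\rho+r}\les\E_2(\rho+r)^{1/2}.
$$
Using also (\ref{ricf}), we get $\|S_1\|_{6,\rho+r}\les\E_2(\rho+r)$. Hence (\ref{Ir}), H\"older's inequality and (\ref{d2f}) give
\begin{equation}\label{d2finf}
\|\nabla^2f\|_{\infty,\rho}\les r^{1/2}\E_2(\rho+r)+r^{-3/2}+\E_2(\rho+r)^{1/2}.
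\end{equation}

We claim that $\E_2(1)\les1$. If $\E_2(1)\ge256$, apply Lemma \ref{pick} to $\E_2$ on $[1,3/2]$. With the resulting $\rho$, $\La$ and $r=\La^{-1/2}$, the right side of (\ref{d2finf}) is $O(\La^{3/4})$. Lemma \ref{lin} with $m=2$ gives $\La\les\La^{3/4}$, which proves the claim.

Taking $\rho=r=1/2$ in (\ref{d2finf}), we now obtain $\|\nabla^2f\|_{\infty,1/2}\les1$. By Lemma \ref{lin} and induction, $\E_m(1/2)\les1$ for all $m$. The pointwise bounds on $\bD^m\bR$ follow from (\ref{sob1}). Those on $\nabla^mf$ follow from (\ref{Qk1}) and (\ref{duh}) by induction on $m$.
\end{proof}

\section{\bf Proof of main theorem I}\label{final}

The bounds in Proposition \ref{all} do not depend on $t_1$. They therefore hold on $[-\tau,0)\times B_{1/2}$, which proves part (i).

For part (ii) we cannot restart the evolution from a slice of $t$, since we do not control the higher derivatives of its second fundamental form. We use a small geodesic disc instead. We need two standard facts from the Cauchy theory of (\ref{EV}) \cite{CB,CBG,Rin}.
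\begin{enumerate}
\item[{\bf L1.}] Smooth data satisfying ({\bf A0}) have a maximal globally hyperbolic development, into which every globally hyperbolic development of the data embeds.
\item[{\bf L2.}] Let a family of smooth data on $\overline B_3$, with momenta in a fixed bounded set, converge in $C^\infty$ to the Euclidean metric with zero second fundamental form and $f=0$. Then eventually the maximal development of $B_3$ contains the cylinder $[0,3/2]\times\overline B_1$, in wave coordinates which extend the given ones. On this cylinder the metric converges to $\bm$ in $C^1$.
\end{enumerate}
The second fact is local existence and continuous dependence for the reduced equations, combined with the finite speed of propagation.

\medskip
{\it Step 1. The disc.} For small $h>0$ let $q_h=(-h,0)$ and
$$
\cS_h=\exp_{q_h}\{y^ie_i:\ |y|\le3h\}.
$$
Recall that $\bg=\bm$ at the origin, and that the Christoffel symbols and the curvature are bounded. Hence, in the chart, the differential of $\exp_{q_h}$ on this disc is the identity up to $O(h)$. So $\cS_h$ is a spacelike graph $t=-h+O(h^2)$, with slope $O(h)$, over a region which contains $B_{2h}$.

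In normal coordinates at $q_h$, the metric is determined by the Jacobi equation along the radial geodesics. Differentiating this equation and using part (i), we see that all derivatives of $\bg$ and $f$ in these coordinates are bounded on $\cS_h$, uniformly in $h$. Moreover $\bg=\bm$ at $y=0$. After the rescaling
$$
(\bg,f,y)\mapsto(h^{-2}\bg,\ h^2f,\ y/h),
$$
the data induced on $\cS_h$ therefore satisfy the hypothesis of {\bf L2} as $h\to0$.

\medskip
{\it Step 2. For small $h$, the disc is acausal in $\bM$.} Suppose that for a sequence $h\to0$ there is a future directed causal curve from $q'\in\cS_h$ to $q\in\cS_h$. By causality $q\ne q'$. Followed to the past from $q$, the curve stays in the chart until it reaches a point $b_h$ with $t=-1/2$ and $|x|\le1$. This part of the curve, which we call $\sigma(t)$, does not meet $\cS_h$ again, since the slope of $\cS_h$ is small. Thus $q'$ lies in the causal past of $b_h$.

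Let $d=q'-q$ in the coordinates, so that $0<|d|\les h$. For a large constant $\kappa$ put
$$
\mu(t)=|d|\,e^{\kappa(t(q)-t)},\qquad\tilde\sigma(t)=\sigma(t)+d-(\mu(t)-|d|)\,\p_t .
$$
Then $|\tilde\sigma-\sigma|\le\mu$ and $\tilde\sigma'=\sigma'+\kappa\mu\,\p_t$. By (\ref{norm}),
$$
\bg(\tilde\sigma',\tilde\sigma')\le-\kappa\mu+C\mu(1+\kappa\mu)^2 .
$$
This is negative if $\kappa$ is large and then $h$ is small. The curve $\tilde\sigma$ starts within $O(h)$ of $b_h$ and ends at $q'$. So there are causal curves which start near $b_h$, pass through $q'$, and return to $b_h$. This contradicts strong causality at a limit point of the $b_h$.

\medskip
{\it Step 3. Conclusion.} By Step 2 and Lemma \ref{glue} below, the maximal development of the interior of $\cS_h$ is contained in $\bM$. For small $h$, the cylinder given by {\bf L2} is therefore a compact subset of $\bM$ with base in $\cS_h$.

Consider a vertical line $t\mapsto(t,x)$ with $|x|\le h/2$, between $\cS_h$ and $t=0$. After the rescaling, it starts at a point of the base with $|y|\le1/2+O(h)$, and its initial velocity is within $O(h)$ of the normal. Its acceleration is $O(h)$, because the Christoffel symbols of the chart are bounded, and its length is at most $1+O(h)$. The metric on the cylinder tends to $\bm$ in $C^1$. For small $h$ the line can therefore reach neither the side nor the top of the cylinder.

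Hence $\U_{h/2}$ is contained in a compact subset of $\bM$. Undoing the normalization of Section \ref{pre} completes the proof of Theorem \ref{main1}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), take coordinates centered at $q$ with $t=\phi$. They define a Lipschitz chart in $\bM$. By Theorem \ref{main1}, some $\U_h$ lies in a compact subset of $\bM$. This subset is closed in $\tilde\bM$, so it contains $q$.

For (b), apply Theorem \ref{main1} at each point of $\{t_*\}\times\Sigma$. Finitely many of the resulting sets $\U_h$ cover the slab outside a compact subset.
\end{proof}

\section{\bf Appendix}

We include the following lemma for completeness. Its proof is a version of the gluing argument of Choquet-Bruhat and Geroch \cite{CBG}.

\begin{lemma}\label{glue}
Let $\bM$ be a maximal globally hyperbolic development, and let $\cS$ be the interior of a compact, acausal, spacelike hypersurface with boundary in $\bM$. Then the domain of dependence $D(\cS)\subset\bM$ is the maximal globally hyperbolic development of the data induced on $\cS$.
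\end{lemma}

\begin{proof}
Bernal and S\'anchez \cite{BS} proved that, in a globally hyperbolic space-time, every compact acausal spacelike hypersurface with boundary is contained in a spacelike Cauchy surface. Let $\Sigma\supset\cS$ be such a surface, and let $\bM'$ be the maximal development of $\cS$. By {\bf L1} we may identify $D(\cS)$ with an open subset of $\bM'$. Let $\bM''$ be obtained by gluing $\bM$ and $\bM'$ along $D(\cS)$.

We show that $\bM''$ is Hausdorff. Let $x_n\in D(\cS)$ converge to $x$ in $\bM$ and to $x'$ in $\bM'$. We may assume that the $x_n$ lie in the causal future of $\Sigma$. Choose $x''\in I^+(x')$ in $\bM'$. The set $K=J^-(x'')\cap\cS$ is compact, and it contains $J^-(x_n)\cap\Sigma$ for large $n$. Hence $J^-(x)\cap\Sigma\subset K$. This means that $x\in D(\cS)$, and so $x=x'$.

An inextendible timelike curve in $\bM''$ contains a segment which is inextendible in $\bM$ or in $\bM'$, so it meets $\Sigma$. It does so only once, since $\Sigma$ divides $\bM''$ into a future and a past part. It follows that $\bM''$ is a globally hyperbolic development of the original data. By maximality $\bM''=\bM$, that is, $\bM'=D(\cS)$.
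\end{proof}

\end{document}
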